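\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\rd}{\partial}\newcommand{\la}{\lambda}\newcommand{\les}{\lesssim}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}\newcommand{\cO}{\mathcal O}
\newcommand{\fz}{\mathfrak z}\newcommand{\td}{\widetilde}
\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf y}
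\newcommand{\sq}{\mathsf q}\newcommand{\sh}{\mathsf h}

\begin{document}

\title[Type II blow-up for the Zakharov system]{Type II blow-up for the energy-critical Zakharov system with prescribed asymptotic profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Zakharov system on $\R^4$ has solutions that blow up in finite time while staying bounded in the energy space. The earlier construction of Krieger and Schmid is conditional on spectral assumptions, and it gives concentration scales $t^p$ with $p$ large and irrational. Our result is unconditional, reaches every $p>3/2$, and allows the asymptotic profile to be prescribed. In particular, every smooth, radial, compactly supported profile whose Schr\"odinger component $z^*$ is nonzero at the origin is left behind by a bubble of scale $\frac3{16}|z^*(0)|t^2$.

We follow the backward construction of Kim--Kwon--Oh and Jendrej--Lawrie--Rodriguez, in which the rate is derived from the interaction of the soliton with the radiation. Two further ingredients are needed. One is a phase correction that gives the virial identity a sign. The other is a Lyapunov function that controls the instability of the bubble without spectral analysis of the linearized flow.
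\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Zakharov system
\begin{equation}\label{eq:Z0}
i\rd_tu+\Delta u=nu,\qquad \rd_t^2n-\Delta n=\Delta|u|^2,\qquad x\in\R^4 .
\end{equation}
It was derived in \cite{Zak} as a model for Langmuir waves in a plasma. The complex field $u$ is the envelope of the electric field, and the real field $n$ is the fluctuation of the ion density. Dimension four is energy-critical, and a basic question there is whether a singularity can form while the energy norm stays bounded. Theorem~\ref{thm:main} shows that it can, with no auxiliary hypothesis.

We use the approach that Kim, Kwon and Oh \cite{KKO} developed for the self-dual Chern--Simons--Schr\"odinger equation, building on the work of Jendrej, Lawrie and Rodriguez \cite{JLR} on wave maps. One prescribes the profile at the blow-up time, extends it to an approximate radiation, and lets this radiation drive the soliton.

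\subsection{The energy-critical Zakharov system}

With an acoustic potential $\phi$, the system becomes
\begin{equation}\label{eq:Z}\tag{Z}
i\rd_tu+\Delta u=nu,\qquad \rd_tn=\Delta\phi,\qquad \rd_t\phi=n+|u|^2 .
\end{equation}
It conserves the \emph{mass} $\|u\|_{L^2}^2$ and the \emph{energy}
\[
E[u,n,\phi]=\int_{\R^4}|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|\nabla\phi|^2 .
\]
The energy space is $\cH=H^1\times L^2\times\dot H^1$, and we write $\dot\cH=\dot H^1\times L^2\times\dot H^1$. A finite-time blow-up solution is of \emph{type II} if it is bounded in $\cH$ up to the blow-up time. The system is invariant under $(u,n,\phi)(t)\mapsto(\bar u,n,-\phi)(-t)$, so we place the singularity at $t=0$ and work with $t>0$.

The \emph{ground state}
\[
W(x)=(1+|x|^2/8)^{-1},\qquad -\Delta W=W^3,\qquad W_\la=\la^{-1}W(\cdot/\la),
\]
yields the static solutions $(e^{i\gamma}W_\la,-W_\la^2,0)\in\dot\cH$. They all have energy $E_W=\frac12\int W^4$. The flow has no scaling symmetry. On a bubble of size $\la$, the Schr\"odinger equation acts in time $\la^2$ and the wave equation in time $\la$.

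\subsection{Known results}

After \cite{GTV,BGHN}, Candy, Herr and Nakanishi \cite{CHN1} found the sharp range of local well-posedness in dimensions $d\ge4$; for $d=4$ it includes $\cH$. In the radial case with $E<E_W$, Guo and Nakanishi \cite{GN} proved a dichotomy between scattering and blow-up in finite or infinite time. Global existence below the ground state, without symmetry, is proved in \cite{CHN2}.

In dimension two, Glangetas and Merle \cite{GM} constructed self-similar blow-up solutions, whose stability is studied by Ghoul, Liu and Masmoudi \cite{GLM}. In dimension three, Yin \cite{Yin} recently constructed asymptotically self-similar blow-up. Liu \cite{Liu} proved finite-time blow-up for radial solutions of negative energy in dimensions two and three, strengthening a theorem of Merle \cite{Mer}. In these dimensions the problem is energy-subcritical, and the energy norm diverges at the singularity.

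The closest work is that of Krieger and Schmid \cite{KS1,KS2}. Following \cite{KST,Per}, they build approximate solutions of \eqref{eq:Z0} of arbitrarily high order. These concentrate the ground state at scale $t^p$ with phase $\alpha\log t$, for irrational and sufficiently large $p$ (in particular $p>9/2$). They then correct them to exact type II solutions, under spectral assumptions whose verification is deferred. We know of no unconditional construction in the literature, and of no result for smaller $p$ or for a prescribed profile.

\subsection{Main result}

\begin{thm}[Type II blow-up with prescribed profile]\label{thm:main}
Let $\nu\in\C$ with $\Re\nu>-1$. Let $g,n^*,\phi^*\in C_c^\infty(\R^4)$ be radial, with $n^*,\phi^*$ real and $g(0)\ne0$. Set $z^*=|x|^\nu g$, $p=2+\frac12\Re\nu$, and
\begin{equation}\label{eq:law}
\fz(t)=g(0)\,\Gamma\Big(\frac\nu2+2\Big)(4it)^{\nu/2},\qquad
\la_*(t)=\frac{3\,t^2|\fz(t)|}{8p(p-1)},\qquad \gamma(t)=\arg\fz(t).
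\end{equation}
Then there are $t_0>0$ and a radial solution $(u,n,\phi)\in C((0,t_0];\cH)$ of \eqref{eq:Z} such that, as $t\to0^+$, $u(t)\to z^*$ in $L^2$ and
\begin{equation}\label{eq:conv}
(u,n,\phi)(t)-\big(e^{i\gamma(t)}W_{\la_*(t)},-W_{\la_*(t)}^2,0\big)\to(z^*,n^*,\phi^*)\quad\text{in }\dot\cH .
\end{equation}
In particular, this solution has a type II blow-up at $t=0$.
\end{thm}

The profile need not be small. This gives the following consequence.

\begin{cor}[Prescribed rate, mass and energy]\label{cor:main}
Let $p>3/2$, $\alpha\in\R$, $M_0>0$ and $E_0\in\R$. There is a type II blow-up solution with mass $M_0$ and energy $E_0$ whose bubble has scale $\ell t^p$ and phase $\gamma_0+\alpha\log t$, for some constants $\ell>0$ and $\gamma_0$. There are also such solutions with arbitrarily small mass and with energy arbitrarily close to $E_W$ whose asymptotic profile is arbitrarily small in $\cH$.
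\end{cor}

\begin{rem}[Smooth profiles]
For $\nu=0$ the theorem covers every smooth, radial, compactly supported profile with $z^*(0)\neq0$. The bubble takes the phase of $z^*(0)$, and
\[
\la_*(t)=\tfrac3{16}|z^*(0)|\,t^2 .
\]
Hence the asymptotic profiles of type II solutions are dense in the radial energy space.
\end{rem}

\begin{rem}[Range of exponents]
The range of $\nu$ is optimal for profiles of this form, because $|x|^\nu g\in H^1(\R^4)$ exactly when $\Re\nu>-1$. We do not know whether a rough acoustic profile can produce a rate $t^p$ with $p\le3/2$.
\end{rem}

\begin{rem}[Regularity and uniqueness]
We only show that the solutions lie in the energy space. The method of \cite{KS1,KS2}, where it applies, gives a much finer description. We also do not claim that the profile determines the solution or its rate.
\end{rem}

\subsection{Strategy of the proof}

We take three ideas from \cite{KKO}. The first is to replace the radiation by an approximate solution, made of a linear evolution and a Taylor polynomial in $t$ placed outside the parabolic region. The second is to leave the soliton unmodified and to correct the modulation parameters instead. The third is to bound the energy in excess of the kinetic energy of the bubble by a one-sided differential inequality. The last two have their origin in \cite{JLR}, and the coupling of energy and virial functionals goes back to \cite{RS,Jen}. The Zakharov system raises two additional problems.

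\subsubsection{The sign of the virial}
The inertia of the bubble comes from the wave equation, while the force on it comes from the Schr\"odinger radiation. The virial identity of \cite{Mer} connects the two, but it contains $\int|\nabla u|^2+n|u|^2$, which has no sign and is linear in the perturbation. We add to the virial a periodic version of $\int|u|^2\arg u$. This replaces the bad term by a nonnegative one (Lemma~\ref{lem:vir}).

\subsubsection{The amplitude of the bubble}
The energy of $(AW_\la,-W_\la^2,0)$ does not depend on $A\in\C$. Thus the energy does not control the amplitude, and its expansion contains an indefinite term. The dynamics of this term takes place on the intermediate time scale $\la^{4/3}$. We describe it by four scalar quantities and find a Lyapunov function for them (Section~\ref{sec:fast}). The leading part of this function is a convexity argument in the spirit of Levine \cite{Lev}. The initial amplitude is then selected by shooting, as in \cite{CMM,Jen}. This analysis needs $\la^{-1/3}\la'\ll1$, which is again the condition $p>3/2$.

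\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:pre} fixes notation and treats the Cauchy problem. The radiation is built in Section~\ref{sec:rad}. Section~\ref{sec:pre2} contains the facts about the ground state and the virial identity. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:con}.

\section{Basic preliminaries}\label{sec:pre}

\subsection{Notation}

All functions of $x\in\R^4$ are radial, $r=|x|$, $\int=\int_{\R^4}dx$, and $\|\cdot\|_q$ is the $L^q$ norm. We write
\[
(h_1,h_2)=\Re\int\bar h_1h_2,\qquad h_\la=\la^{-1}h(\cdot/\la),\qquad \Lambda=r\rd_r+1,\qquad [h]=|h|+r|\rd_rh| ,
\]
and $W_\la^k=(W_\la)^k$. The inequalities of Sobolev, Hardy and Strauss,
\[
\|h\|_4+\|r^{-1}[h]\|_2+\|rh\|_\infty\les\|\nabla h\|_2 ,
\]
are used without comment. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

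Implicit constants, and the constants $c,C>0$, may depend on $(\nu,g,n^*,\phi^*)$. They never depend on the times $\tau<t_0$ introduced below, and $t_0$ is always taken small. The symbol $t^{0+}$ stands for $t^\delta$ with some $\delta=\delta(\nu)>0$ that may change from line to line. We put
\[
s=\Re\nu>-1,\qquad \beta=t^{p-1},\qquad L=|\log t| .
\]
Then $|\fz|\sim t^{s/2}=\beta/t$, $\la_*\sim t\beta$ and $\gamma'=\Im\nu/(2t)$.

\subsection{Cauchy theory}

Let $v=n+i|\nabla|\phi$, and let $\cH^k$ be the space in which $(u,v)\in H^{k+1}\times H^k$. Thus $\cH^0=\cH$. We use the local theory and the persistence of regularity theorem of \cite{CHN1}. For part (i) with $k\ge1$, see also \cite{GTV}.

\begin{thm}[\cite{CHN1}]\label{thm:CHN}
Let $k\ge0$ be an integer.
\begin{enumerate}
\item[(i)] The system \eqref{eq:Z} is locally well-posed in $\cH^k$, and mass and energy are conserved. For $k\ge1$, the time of existence depends only on the norm of the data.
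\item[(ii)] Let $(u,v)$ solve the Duhamel form of \eqref{eq:Z} on a bounded interval $I$, with $u\in L^\infty_tH^{1/2}\cap L^2_tW^{1/2,4}$ and $v\in L^\infty_tL^2$. If it belongs to $\cH^k$ at one time, then it is the solution from \textup{(i)}, and it is continuous and bounded in $\cH^k$ on $I$.
\end{enumerate}
\end{thm}

We call a solution \emph{smooth} if it lies in every $\cH^k$. The next lemma provides the Strichartz bound required in (ii). Its proof is a normal form argument of the kind used in \cite{BGHN}.

\begin{lem}[A priori Strichartz bound]\label{lem:str}
For every $K$ there is $\epsilon_0>0$ with the following property. Consider a smooth solution on an interval of length at most $1$, bounded by $K$ in $\cH$. Suppose that $n=n^{(1)}+n^{(2)}$ with $\|n^{(1)}\|_{L^\infty H^3}\le K'$ and $\|n^{(2)}\|_{L^\infty L^2}\le\epsilon_0$. Then $\|u\|_{L^2W^{1/2,4}}\le C(K,K')$.
\end{lem}

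\begin{proof}
We may assume that the interval is compact. Let $P_M$, for dyadic $M\ge1$, be the Littlewood--Paley projections. It suffices to bound the finite quantity
\[
X=\sup_MM^{3/4}\|P_Mu\|_{L^2L^4}.
\]
Bounded frequencies are controlled by $K$. We may therefore take $M$ so large that the part $n_M$ of $n$ at frequencies comparable to $M$ obeys $\|n_M\|_2\les\epsilon_0$. We also have $\|\rd_tn_M\|_2\les KM$.

Let $u_{\rm lo}=P_{\le M/8}u$ and $u_{\rm hi}=u-u_{\rm lo}$. By Bernstein's inequality,
\begin{gather*}
\|u_{\rm hi}\|_{L^2L^4}\les M^{-3/4}X,\qquad \|u_{\rm lo}\|_{L^2L^\infty}\les M^{1/4}X,\\
\|\rd_tu_{\rm lo}\|_{L^2L^4}\les M^{5/4}X+M\|nu_{\rm lo}\|_{L^2L^2}+M^2\|nu_{\rm hi}\|_{L^2L^{4/3}}\les(1+K)M^{5/4}X .
\end{gather*}
Hence $\td u=\Delta^{-1}P_M(nu_{\rm lo})=\Delta^{-1}P_M(n_Mu_{\rm lo})$ satisfies
\[
\|\td u\|_{L^\infty L^2}+\|\td u\|_{L^2L^4}+\|\rd_t\td u\|_{L^2L^{4/3}}\les K^2M^{-1}+(1+K)\epsilon_0M^{-3/4}X .
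\]
Next, $(i\rd_t+\Delta)(P_Mu-\td u)=P_M(nu_{\rm hi})-i\rd_t\td u$, and
\[
\|n^{(1)}u_{\rm hi}\|_{L^1L^2}\les KK'M^{-1},\qquad \|n^{(2)}u_{\rm hi}\|_{L^2L^{4/3}}\les\epsilon_0M^{-3/4}X .
\]
The endpoint Strichartz estimate \cite{KT} gives $X\le C(K,K')+C(1+K)\epsilon_0X$. We conclude by taking $\epsilon_0$ small.
\end{proof}

\section{The approximate radiation}\label{sec:rad}

For a triple $(z,n_z,\phi_z)$, the errors in \eqref{eq:Z} are
\[
\Psi_1=i\rd_tz+\Delta z-n_zz,\qquad \Psi_2=\rd_tn_z-\Delta\phi_z,\qquad \Psi_3=\rd_t\phi_z-n_z-|z|^2 .
\]
The following is the counterpart of \cite[Proposition 3.1]{KKO}.

\begin{prop}[Approximate radiation]\label{prop:rad}
For each $\tau\in(0,1)$ there are smooth, radial, compactly supported functions $(z,n_z,\phi_z)$ on $[\tau,1]\times\R^4$, with $n_z,\phi_z$ real, for which the following hold uniformly in $\tau$.
\begin{enumerate}
\item \textup{(Profile)} $\|(z,n_z,\phi_z)(t)-(z^*,n^*,\phi^*)\|_{\cH}\le o_{t\to0}(1)$.
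\item \textup{(Pointwise bounds)} We have
\begin{gather}
[z-\fz]+t|\rd_t(z-\fz)|\les t^{1/4}|\fz|\qquad\text{for }r\le t^{3/4},\label{eq:zin}\\
\|z\|_\infty+t\|\rd_tz\|_\infty\les1+t^{s/2},\qquad \|n_z\|_\infty+t\|\rd_tn_z\|_\infty\les1 .\label{eq:zinf}
\end{gather}
\item \textup{(Errors)} $\Psi_2=0$ for $r\le t^{1/2}$, and
\begin{equation}\label{eq:Psi}
\|\Psi_1\|_{H^1}\les t^{-1/2}\beta,\qquad \|\Psi_2\|_2+\|\nabla\Psi_3\|_2\les t^{s+1/2}\les t^{0+}\beta/t .
\end{equation}
\end{enumerate}
\end{prop}

\subsection{The linear evolution}

\begin{lem}\label{lem:lin}
Let $g$ be any radial Schwartz function, $z^*=r^\nu g$ and $z_{\rm lin}=e^{it\Delta}z^*$. For $0<t\le1$ and integers $k,J\ge0$,
\begin{align}
|\nabla^kz_{\rm lin}|&\les t^{(s-k)/2}&&(r\le2t^{1/2}),\label{eq:lin1}\\
\Big|\nabla^k\Big(z_{\rm lin}-\sum_{j<J}\frac{(it\Delta)^j}{j!}z^*\Big)\Big|&\les t^Jr^{s-2J-k}+t^{s+2-k}r^{-s-4+k}&&(r\ge t^{1/2}).\label{eq:lin2}
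\end{align}
Moreover, $z_{\rm lin}$ satisfies \eqref{eq:zin} if $g(0)\ne0$.
\end{lem}

\begin{proof}
We have $z_{\rm lin}(t,t^{1/2}y)=t^{\nu/2}(e^{i\Delta}h)(y)$, where $h(y)=|y|^\nu g(t^{1/2}y)$. Let $S^\ell$ be the class of smooth functions whose $k$-th derivatives are $O(\langle y\rangle^{\ell-k})$ for all $k$. The operators $e^{i\varsigma\Delta}$, $0\le\varsigma\le1$, are uniformly bounded on $S^\ell$. Indeed, they commute with derivatives and translations, and they send each piece of a unit-scale partition of unity to a rapidly decaying function.

The function $(1-\chi(|y|))h$ is bounded in $S^s$ uniformly in $t$. So its image under $e^{i\Delta}$ is bounded in $S^s$, and the Taylor remainder of order $J$ in $\varsigma$ is bounded in $S^{s-2J}$. For the other part,
\[
e^{i\Delta}(\chi h)(y)=(4\pi i)^{-2}e^{i|y|^2/4}\,\mathcal F\big(e^{i|\cdot|^2/4}\chi h\big)(y/2).
\]
The Fourier transform of $|y|^\nu$ times a test function lies in $S^{-s-4}$, as a dyadic decomposition shows. Hence the $k$-th derivatives of this part are $O(\langle y\rangle^{-s-4+k})$. Undoing the scaling gives \eqref{eq:lin1} and \eqref{eq:lin2}.

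Now write $z^*=g(0)r^\nu e^{-r^2}+r^{\nu+2}\td g$, with $\td g$ Schwartz. A Gamma integral gives
\[
e^{it\Delta}\big(g(0)r^\nu e^{-r^2}\big)(0)=\fz(t)(1+4it)^{-\nu/2-2}.
\]
To the second term we apply \eqref{eq:lin1} with $\nu+2$ in place of $\nu$ and $k=0,2$. It follows that $|z_{\rm lin}-\fz|+t|\rd_t(z_{\rm lin}-\fz)|\les t|\fz|$ at $x=0$. The mean value theorem and \eqref{eq:lin1} with $k=1,3$ then give \eqref{eq:zin}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rad}}

\textbf{Step 1.} Definition.

Let $(n_{\rm lin},\phi_{\rm lin})$ solve $\rd_tn=\Delta\phi$, $\rd_t\phi=n$ with data $(n^*,\phi^*)$. It is smooth and compactly supported. On $\{r>0\}$, let $\sum t^j(z_j,n_j,\phi_j)$ be the formal power series solution of \eqref{eq:Z} with data $(z^*,n^*,\phi^*)$. Subtract from each coefficient the corresponding coefficient of the linear evolution, and call the result $(\td z_j,\td n_j,\td\phi_j)$. These vanish for $j=0$, and
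\begin{gather*}
(j+1)\td z_{j+1}=i\Delta\td z_j-i\sum_{k\le j}n_kz_{j-k},\qquad (j+1)\td n_{j+1}=\Delta\td\phi_j,\\
(j+1)\td\phi_{j+1}=\td n_j+\sum_{k\le j}z_k\bar z_{j-k}.
\end{gather*}
Write $h\in\cO(\ell)$ if $h$ has bounded support and $|\rd_r^kh|\les_kr^{\ell-k}$ for all $k$. Since $2s+2>0$, induction gives
\[
z_j\in\cO(s-2j),\quad n_j\in\cO(-2j),\quad \td z_j\in\cO(s+2-2j),\quad \td n_j,\td\phi_j\in\cO(2s+2-2j).
\]
Fix an integer $J>s+2$ and set
\[
(z,n_z,\phi_z)=(z_{\rm lin},n_{\rm lin},\phi_{\rm lin})+\big(1-\chi(r/t^{1/2})\big)\sum_{j=1}^Jt^j(\td z_j,\td n_j,\td\phi_j).
\]
The correction vanishes for $r\le t^{1/2}$ and is $O(t^{1/2})$ in $\cH$. It is bounded in $L^\infty$, and so is its image under $t\rd_t$. Parts (1) and (2) now follow from Lemma~\ref{lem:lin}. For \eqref{eq:zinf} we use $\rd_tz_{\rm lin}=i\Delta z_{\rm lin}$, and we apply \eqref{eq:lin2} with no Taylor terms when $r\le1$ and with $J$ terms when $r\ge1$.

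\smallskip\textbf{Step 2.} Errors.

For $r\le2t^{1/2}$, estimating each term separately gives
\[
|\rd_r^k\Psi_1|\les t^{(s-k)/2}\quad(k=0,1),\qquad |\Psi_2|\les t^s,\qquad |\rd_r\Psi_3|\les t^{s-1/2}.
\]
Also $\Psi_2=0$ for $r\le t^{1/2}$. For $r\ge2t^{1/2}$, the difference $z-\sum_{j<J}t^jz_j$ obeys the bound \eqref{eq:lin2}, and $[n_z-\sum_{j<J}t^jn_j]\les t^Jr^{-2J}$. In this region $|z|\les r^s$ and $[n_z]\les1$. The recursion cancels all powers $t^j$ with $j<J$, so that
\begin{gather*}
|\rd_r^k\Psi_1|\les t^Jr^{s-2J-k}+t^{s+2-k}r^{-s-4+k}\quad(k=0,1),\\
|\Psi_2|\les t^Jr^{2s-2J},\qquad |\rd_r\Psi_3|\les t^Jr^{2s-2J-1}+t^{s+1}r^{-3}.
\end{gather*}
These bounds are square integrable at infinity because $s>-1$ and $J>s+2$. Integration gives \eqref{eq:Psi}.

\smallskip\textbf{Step 3.} Compact support.

Replace $z$ by $\chi(r/R)z$. By \eqref{eq:lin2}, this changes $z$ and $\Psi_1$ in $H^1$, and $\Psi_3$ in $\dot H^1$, by $O_\tau(R^{-s-1})$ on $[\tau,1]$. For $R=R(\tau)$ large, all the estimates survive. \qed

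\section{Preliminaries for the construction}\label{sec:pre2}

\subsection{The acoustic potential of a dilating bubble}

Let $\cZ\in\dot H^1$ solve $\Delta\cZ=2W\Lambda W$. Then
\begin{equation}\label{eq:Zdef}
\rd_\la(-W_\la^2)=\la^{-1}(r\rd_r+2)W_\la^2=\Delta\cZ_\la .
\end{equation}
With $y=r^2/8$ we have $r^3\rd_r\cZ=64k(y)$, where $k(0)=0$ and $k'=y(1-y)(1+y)^{-3}$. In particular $[\cZ]\les\langle r\rangle^{-2}\log(2+r)$. Two integrations by parts give
\[
c_0\coloneqq\|\nabla\cZ\|_2^2=512\pi^2\int_0^\infty\frac{k^2}{y^2}\,dy=1024\pi^2\int_0^\infty\frac{y^2(y-1)}{(1+y)^5}\,dy=\frac{512\pi^2}3 .
\]
Also $\int W^3=32\pi^2$ and $\int W^3\Lambda W=0$. We set
\begin{equation}\label{eq:f}
f(t)=64\pi^2|\fz(t)|,\qquad b_*=\la_*'\sim\beta,\qquad\text{so that}\quad c_0b_*'=f .
\end{equation}

\subsection{Decomposition and coercivity}

If $N$ is close in $L^2$ to some $-W_{\la_0}^2$, the implicit function theorem gives a unique $\la$ near $\la_0$ with $\int NW_\la\Lambda W_\la=0$. For $U\in\dot H^1$ we put $A=\int UW_\la^3/\int W^4\in\C$. This yields
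\begin{equation}\label{eq:dec}
U=AW_\la+w,\quad N=-W_\la^2+m,\qquad \int wW_\la^3=\int mW_\la\Lambda W_\la=0 .
\end{equation}
The parameters $\la$ and $A$ are $C^1$ functions of $(U,N)$. Let $\cL_\la=-\Delta-W_\la^2$ and
\[
\theta=\arg A,\qquad a=|A|^2-1,\qquad \mu=\int mW_\la^2 .
\]
Since $\cL_\la W_\la=0$, we have the identities
\begin{gather}
-\Delta U+NU=\cL_\la w+AW_\la m+mw,\label{eq:id1}\\
N+|U|^2=aW_\la^2+m+2W_\la\Re(\bar Aw)+|w|^2,\label{eq:id2}\\
\int|\nabla U|^2+N|U|^2+\tfrac12N^2=E_W+\cQ+a\mu+\int m|w|^2,\label{eq:id3}
\end{gather}
where $\cQ=(\cL_\la w,w)+2(AW_\la m,w)+\frac12\|m\|_2^2$.

\begin{lem}[Coercivity]\label{lem:coer}
If $|a|\le\frac12$, then $\cQ\sim\|\nabla w\|_2^2+\|m\|_2^2$.
\end{lem}

\begin{proof}
Take $\la=1$. By stereographic projection (see \cite{BE}), the radial problem $-\Delta h=eW^2h$ has the simple eigenvalues $e_\ell=\frac12(\ell+1)(\ell+2)$, $\ell\ge0$. Its eigenfunctions form an orthonormal basis of the radial part of $L^2(W^2dx)$, and the first two are multiples of $W$ and $\Lambda W$. Let $w_\ell$ and $m_\ell$ be the coefficients of $w$ and $m/W$. Then $w_0=m_1=0$, $\|\nabla w\|_2^2=\sum e_\ell|w_\ell|^2$, $\|m\|_2^2=\sum m_\ell^2$, and
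\[
\cQ=\sum_\ell(e_\ell-1)|w_\ell|^2+2m_\ell\Re(\bar Aw_\ell)+\tfrac12m_\ell^2 .
\]
The mixed term occurs only for $\ell\ge2$, where $e_\ell-1\ge5$. Its modulus is at most $\frac{15}4|w_\ell|^2+\frac25m_\ell^2$.
\end{proof}

\subsection{A virial identity with a phase correction}

Choose a smooth, even, $2\pi$-periodic function $\psi$ such that $\psi=0$ on $[0,\pi/8]$, $\psi(\pi-\vartheta)=\frac\pi2-\psi(\vartheta)$ and $|\psi'|\le1$. Then $\cos2\psi$ has mean zero, so
\[
\Theta(\vartheta)=\int_0^\vartheta\cos2\psi
\]
is $2\pi$-periodic. It satisfies $\Theta(\vartheta)=\vartheta$ for $|\vartheta|\le\pi/8$. Below, $\Theta$ and its derivatives are evaluated at $\arg U$. For a smooth, radial, compactly supported weight $\omega$, define
\begin{align*}
V_\omega[U]&=\int\omega\big(r\Im(\bar U\rd_rU)+2|U|^2\Theta\big),\\
\cM[U]&=\omega\big(r\rd_rU+(2-\Theta'+2i\Theta)U\big)+\tfrac12r(\rd_r\omega)U .
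\end{align*}
The map $U\mapsto(2-\Theta'+2i\Theta)U$ is homogeneous of degree one and smooth away from $0$. It is therefore Lipschitz on $\C$.

\begin{lem}[Corrected virial identity]\label{lem:vir}
Let $\omega(t,r)\ge0$, and let $U$ be a smooth radial solution of $i\rd_tU+\Delta U=H$. Then
\begin{equation}\label{eq:vir}
\frac d{dt}V_\omega[U]\ge2(H,\cM[U])+V_{\rd_t\omega}[U]-C\int\big(|r\rd_r\omega|+|r^2\rd_r^2\omega|\big)\frac{[U]^2}{r^2}.
\end{equation}
Moreover, for real $N$,
\begin{equation}\label{eq:virN}
2(NU,\cM[U])=\int N\big\{\omega(r\rd_r+2)|U|^2+r(\rd_r\omega)|U|^2+2\omega(1-\Theta')|U|^2\big\}.
\end{equation}
\end{lem}

\begin{proof}
The function $|U|^2\Theta$ is $C^1$ on $\C$, with gradient $(2\Theta+i\Theta')U$. Thus the gradient of $V_\omega$ is $-2i\cM[U]$, and
\[
\tfrac d{dt}V_\omega[U]=2(\rd_rU,\rd_r\cM[U])+2(H,\cM[U])+V_{\rd_t\omega}[U].
\]
Where $U\ne0$, write $\rd_rU=(X+iY)e^{i\arg U}$. Almost everywhere on $\{U=0\}$ we have $\rd_rU=0$, and we set $X=Y=0$ there. Then
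\[
\Re\big\{\overline{\rd_rU}\,\rd_r\big((2i\Theta-\Theta')U\big)\big\}=\Theta'(Y^2-X^2)-\Theta''XY .
\]
The part $r\rd_rU+2U$ contributes $X^2+Y^2$ after one integration by parts. Up to terms bounded by the last integral in \eqref{eq:vir}, $2(\rd_rU,\rd_r\cM[U])$ therefore equals
\begin{multline*}
2\int\omega\big\{(1-\Theta')X^2+(1+\Theta')Y^2-\Theta''XY\big\}\\
=4\int\omega\big\{X^2\sin^2\psi+Y^2\cos^2\psi+2\psi'XY\sin\psi\cos\psi\big\}.
\end{multline*}
This is nonnegative because $|\psi'|\le1$. The identity \eqref{eq:virN} is immediate from the definition of $\cM$.
\end{proof}

\section{Construction of the blow-up solutions}\label{sec:con}

\subsection{Formal derivation of the rate}

Suppose that $u\approx z+e^{i(\gamma+\theta)}W_\la$ and $n\approx n_z-W_\la^2$. By \eqref{eq:Zdef}, $\phi\approx\phi_z+\la'\cZ_\la$, so the bubble has kinetic energy $\frac{c_0}2(\la')^2$. Its interaction with the radiation, through the term $\int n|u|^2$, is approximately
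\[
-2|\fz|\cos\theta\int W_\la^3=-f\la\cos\theta .
\]
This favors the relative phase $\theta=0$, and it then gives the law $c_0\la''=f$. By \eqref{eq:f}, the solution with $\la(0)=\la'(0)=0$ is $\la_*$. The rest of this section proves that this regime is realized.

\subsection{Reduction to uniform estimates}

Fix $0<\tau<t_0$ and take the radiation of Proposition~\ref{prop:rad}. We write
\[
u=z+e^{i\gamma}U,\qquad n=n_z+N,\qquad \phi=\phi_z+\Phi,\qquad \td z=e^{-i\gamma}z .
\]
Then \eqref{eq:Z} becomes
\begin{equation}\label{eq:sys}
\begin{gathered}
i\rd_tU+\Delta U=NU+N\td z+\cR,\qquad \cR=(n_z+\gamma')U-e^{-i\gamma}\Psi_1,\\
\rd_tN=\Delta\Phi-\Psi_2,\qquad \rd_t\Phi=N+|U|^2+2\Re(\bar U\td z)-\Psi_3 .
\end{gathered}
\end{equation}
We decompose $(U,N)$ as in \eqref{eq:dec} and set
\[
\cN^2=\|\nabla w\|_2^2+\|m\|_2^2+\|\nabla\Phi\|_2^2+\beta^2,\qquad \kappa=t^{-p/3}.
\]
Note that $\kappa\beta=t^{(s+1)/3}$ is a positive power of $t$.

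At time $\tau$ we take the smooth data
\begin{equation}\label{eq:data}
U=(1+\kappa\xi)\chi(r)W_{\la_*},\quad N=-W_{\la_*}^2,\quad \Phi=b_*\cZ_{\la_*},\qquad \xi\in\R,\ |\xi|\le L^{5/2}\beta ,
\end{equation}
where all functions of time are evaluated at $\tau$. For these data,
\begin{equation}\label{eq:data2}
\la=\la_*,\quad m=0,\quad \theta=0,\quad \|\nabla w\|_2\les\la,\quad A=1+\kappa\xi+O(\la^4),\quad \|U\|_2\les\la L^{1/2}.
\end{equation}
The first bootstrap hypothesis is
\begin{equation}\label{eq:H1}\tag{H1}
\tfrac12\la_*\le\la\le2\la_*,\qquad |\theta|\le\tfrac\pi{16},\qquad \cN+\kappa^{-1}|a|\le L^3\beta .
\end{equation}

\begin{prop}[Uniform estimates]\label{prop:main}
There is $t_0>0$ such that, for every $\tau\in(0,t_0)$, some choice of $\xi$ in \eqref{eq:data} gives a smooth solution on $[\tau,t_0]$ that satisfies \eqref{eq:H1} and
\[
|\la/\la_*-1|+|\theta|\les L^{-1/2},\qquad \|U\|_2\les t^{1/2}\beta .
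\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:main}]
Take $\tau_k\to0$, and let $(u_k,n_k,\phi_k)$ be the corresponding solutions. They are uniformly bounded in $\cH$, and their time derivatives are bounded in $H^{-1}\times\dot H^{-1}\times L^2$. We apply Lemma~\ref{lem:str} with
\begin{equation}\label{eq:split}
n^{(1)}=n^*-W_\la^2,\qquad n^{(2)}=m+n_z-n^* .
\end{equation}
For small $t_0$, it bounds $u_k$ in $L^2([t_1,t_0];W^{1/2,4})$ for each $t_1>0$.

Along a subsequence, the solutions converge weakly in $\cH$ at every $t\in(0,t_0]$, and $u_k$ converges strongly in $L^2_{\rm loc}$, locally uniformly in time. This is enough to pass to the limit in $n_ku_k$ and $|u_k|^2$. The limit solves \eqref{eq:Z} with $nu\in L^\infty L^{4/3}$ and $|u|^2\in L^\infty L^2$, so it also solves the Duhamel form. It inherits the Strichartz bound, and Theorem~\ref{thm:CHN}(ii) shows that it lies in $C((0,t_0];\cH)$.

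By Propositions~\ref{prop:rad} and~\ref{prop:main}, the two convergences in Theorem~\ref{thm:main} hold for $(u_k,n_k,\phi_k)$ with a rate independent of $k$. They pass to the limit by weak lower semicontinuity. Finally, \eqref{eq:conv} shows that $n(t)$ has no limit in $L^2$ as $t\to0$, so the solution cannot be continued to $t=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $\nu=2(p-2)+2i\alpha$. Letting $t\to0$ shows that the solution has mass $\|z^*\|_2^2$ and energy $E_W+E[z^*,n^*,\phi^*]$. The last claim follows by taking $n^*=\phi^*=0$ and $g$ small.

For the first claim, normalize $g$ so that $\|z^*\|_2^2=M_0$, and choose $n^*$ with $\int n^*|z^*|^2+\frac12(n^*)^2<0$. The profiles $(R^2z^*(Rx),R^4n^*(Rx),0)$ are admissible and have mass $M_0$. Their energy tends to $-\infty$ as $R\to\infty$. A suitable $\phi^*$ then raises the total energy to $E_0$.
\end{proof}

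\subsection{Bounds under the bootstrap hypothesis}

From now on we consider the smooth solution with data \eqref{eq:data}, on an interval starting at $\tau$ on which \eqref{eq:H1} holds. Then
\begin{equation}\label{eq:rel}
\la\sim t\beta\sim\kappa^{-3},\quad f\la\sim\beta^2,\quad \kappa\cN+|a|+t^{1/2}(\|z\|_\infty+t\|\rd_tz\|_\infty)\les t^{0+}.
\end{equation}
Since $\beta\le\cN\le L^3\beta$, any term $O(t^{0+}\cN^2)$ is also $O(t^{0+}\beta^2)$ and $O(L^{-1}\cN^2)$.

We need two logarithmic cutoffs. For $0<\alpha_2<\alpha_1$, the function
\[
\chi\Big(1+\frac{\alpha_1-\log r/\log t}{\alpha_1-\alpha_2}\Big)
\]
equals $1$ for $r\le t^{\alpha_1}$ and $0$ for $r\ge t^{\alpha_2}$. Its derivatives of positive order with respect to $t\rd_t$ and $r\rd_r$ are $O(L^{-1})$. Let
\begin{itemize}
\item $\omega$ be this cutoff with transition region $t\le r\le t^{3/4}$;
\item $\td\omega$ be this cutoff with transition region $t\beta^{1/3}\le r\le t\beta^{1/6}$.
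\end{itemize}
The first serves the Schr\"odinger equation, and the second serves the wave equation.

\begin{lem}[Basic bounds and interaction terms]\label{lem:basic}
For $R\ge\la$ we have
\begin{gather}
\|r^{-1}[U]\|_{L^2(r\ge R)}+\|rU\|_{L^\infty(r\ge R)}\les\cN+\frac\la R,\quad \|N\|_{L^2(r\ge R)}\les\cN+\frac{\la^2}{R^2},\label{eq:tail}\\
\|[U]\|_{L^2(r\le t^{3/4})}\les t^{3/4}\cN,\label{eq:loc}\\
\|W_\la^2z\|_{4/3}\les\beta^2,\qquad \|U\|_2\les t^{1/2}\beta,\qquad \|\cR\|_2\les t^{-1/2}\beta .\label{eq:L2}
\end{gather}
Moreover, up to errors $O(t^{0+}\beta^2)$,
\begin{equation}\label{eq:int}
2\int N\bar U\td z=2\int\omega N\bar U\td z=-f\la e^{-i\theta},\qquad 2t\int N\bar Ue^{-i\gamma}\rd_tz=-\tfrac\nu2f\la e^{-i\theta}.
\end{equation}
\end{lem}

\begin{proof}
The bounds \eqref{eq:tail} and \eqref{eq:loc} follow from \eqref{eq:dec} and $[W_\la]\les\la/(\la^2+r^2)$. Next, $\|W_\la^2\|_{4/3}\sim\la$ and $\|W_\la^2\|_{L^{4/3}(r\ge R)}\les\la^2/R$. Splitting at $r=t^{3/4}$ and using \eqref{eq:zin} and \eqref{eq:zinf}, we get
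\begin{equation}\label{eq:Wz}
\|W_\la^2(z-\fz)\|_{4/3}+t\|W_\la^2\rd_t(z-\fz)\|_{4/3}\les t^{1/4}\la|\fz|+t^{-5/4}\la^2\les t^{1/4}\beta^2 .
\end{equation}
This gives the first bound in \eqref{eq:L2}. By \eqref{eq:sys} and \eqref{eq:Psi},
\[
\frac d{dt}\|U\|_2^2\les\|W_\la^2z\|_{4/3}\|U\|_4+\big(\cN\|z\|_\infty+\|\Psi_1\|_2\big)\|U\|_2\les\beta^2+t^{-1/2}\beta\|U\|_2 .
\]
Integrating from $\tau$ and using \eqref{eq:data2} proves the bound on $U$. The bound on $\cR$ follows.

In \eqref{eq:int}, the contribution of $m$ is $O\big(\cN\|U\|_2(\|z\|_\infty+t\|\rd_tz\|_\infty)\big)=O(t^{0+}\beta^2)$. In the contribution of $-W_\la^2$, \eqref{eq:Wz} lets us replace $z$ by $\fz$ and $t\rd_tz$ by $\frac\nu2\fz$. It remains to note that $\int W_\la^2\bar U=32\pi^2\la\bar A+O(\la\cN)$, with or without the weight $\omega$, and that $|A|=1+O(t^{0+})$.
\end{proof}

\subsection{Modulation estimates}

Let $D=\td\omega(r\rd_r+2)+\frac12r\rd_r\td\omega$, which is an antisymmetric operator. The refined scale and its velocity are
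\[
\zeta=\la-\frac1{c_0}\int m\,\td\omega\cZ_\la,\qquad b=\frac V{c_0\zeta},\qquad\text{where}\quad V=V_\omega[U]-\int ND\Phi .
\]

\begin{lem}[Control of $\zeta$]\label{lem:zeta}
We have $|\la'|\les\cN$ and $\zeta=\la(1+O(t^{0+}))$. Both $c_0\zeta'$ and $c_0b$ equal $(\nabla\Phi,\nabla\cZ_\la)+O(t^{0+}\beta)$.
\end{lem}

\begin{proof}
By \eqref{eq:Zdef}, $\rd_tm=\Delta\Phi-\Psi_2-\la'\Delta\cZ_\la$. Differentiating the orthogonality condition for $m$ gives
\[
\la'\big(2\|W\Lambda W\|_2^2+O(\cN)\big)=O\big(\cN+\la\|\Psi_2\|_2\big),
\]
so $|\la'|\les\cN$. The decay of $\cZ$ gives
\begin{equation}\label{eq:Ztail}
\|r^{-1}[\cZ_\la]\|_{L^2(r\ge t\beta^{1/3})}\les L\beta^{2/3},\quad \|\td\omega\cZ_\la\|_2\les L^{3/2}\la,\quad \|\rd_t(\td\omega\cZ_\la)\|_2\les L^{3/2}\cN .
\end{equation}
The estimate for $\zeta$ follows. Since $\Psi_2\td\omega=0$, we also get
\[
\frac d{dt}\int m\,\td\omega\cZ_\la=-(\nabla\Phi,\nabla\cZ_\la)+c_0\la'+O\big(L\beta^{2/3}\cN+L^{3/2}\cN^2\big),
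\]
which is the claim for $\zeta'$.

By \eqref{eq:loc}, $|V_\omega[U]|\les t^{3/2}\cN^2$. Also $|\int mD\Phi|\les t\beta^{1/6}\cN^2$, and by \eqref{eq:Zdef},
\[
\int W_\la^2D\Phi=\int W_\la^2(r\rd_r+2)\Phi+O(\la\beta^{2/3}\cN)=\la(\nabla\Phi,\nabla\cZ_\la)+O(\la\beta^{2/3}\cN).
\]
The three errors are $O(t^{0+}\la\beta)$, which proves the claim for $b$.
\end{proof}

\begin{lem}[Control of $b$]\label{lem:b}
We have
\begin{equation}\label{eq:b}
c_0b'\ge f+2f(1-\cos\theta)-\frac{C\cN^2}{\la L}.
\end{equation}
\end{lem}

\begin{proof}
In this proof a term is called negligible if it is $O(L^{-1}\cN^2)$.

\smallskip\textbf{Step 1.} The two virial identities.

Apply \eqref{eq:vir} with $H=NU+N\td z+\cR$. The last integral there is negligible by \eqref{eq:tail} with $R=t$. By \eqref{eq:loc} and \eqref{eq:L2}, so are $V_{\rd_t\omega}[U]=O(t^{1/2}\cN^2)$ and $(\cR,\cM[U])=O(t^{1/4}\beta\cN)$.

For the wave part, $\int NDN=0$, and integration by parts gives
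\[
-\int\Delta\Phi\,D\Phi=\int\td\omega|\nabla\Phi|^2+O(L^{-1}\cN^2).
\]
The error $\Psi_2$ does not meet the support of $\td\omega$. By \eqref{eq:Psi} and \eqref{eq:tail},
\begin{gather*}
\Big|\int ND\Psi_3\Big|\les\|rN\|_{L^2(r\le t)}\|\nabla\Psi_3\|_2\les(\la+t\cN)\,t^{0+}\beta/t,\\
\Big|\int N(\rd_tD)\Phi\Big|\les\beta^{1/6}(\cN+\beta^{4/3})\cN ,
\end{gather*}
and both are negligible. Therefore
\[
V'\ge\int\td\omega|\nabla\Phi|^2+I_1+I_2-CL^{-1}\cN^2,
\]
where
\[
I_1=2(NU,\cM[U])-\int ND|U|^2,\qquad I_2=2(N\td z,\cM[U])-2\int ND\Re(\bar U\td z).
\]

\smallskip\textbf{Step 2.} The term $I_1$ is negligible.

We use \eqref{eq:virN}. Where $|w|\le\frac1{10}W_\la$, we have $|\arg U|\le\pi/8$ and hence $\Theta'=1$. Elsewhere, $|U|\les|w|$ and $|N|\les|m|+|w|^2$. Thus the term containing $1-\Theta'$ is $O(\cN^3)$. The remaining terms of $I_1$ cancel for $r\le t\beta^{1/3}$. By \eqref{eq:tail}, what is left is at most
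\[
C\int_{r\ge t\beta^{1/3}}|N||U|[U]\les(\cN+\beta^{4/3})(\cN+\beta^{2/3})^2\les t^{0+}\beta^2 .
\]

\smallskip\textbf{Step 3.} The force.

The integrand of $I_2$ is supported in $r\le t^{3/4}$, where \eqref{eq:zin} holds. We replace $N$ by $-W_\la^2$ and $U$ by $AW_\la$. Since $|\cM[U]-\cM[AW_\la]|\les[w]$, the error is at most
\[
C|\fz|\int_{r\le t^{3/4}}\big(|m|[U]+W_\la^2[w]\big)\les t^{s/2}(t^{3/4}\cN^2+\la\cN)\les t^{0+}\beta^2 .
\]
We then replace $\td z$ by $|\fz|$ and both cutoffs by $1$. This costs $O(t^{0+}|\fz|\la)=O(t^{0+}\beta^2)$. Now $\cM[AW_\la]$ becomes $A(\Lambda W_\la+2i\theta W_\la)$, and $D(AW_\la)$ becomes $A(\Lambda W_\la+W_\la)$. Up to negligible terms,
\[
I_2=2|\fz|\Re\big(A(1-2i\theta)\big)\int W_\la^3=f\la(\cos\theta+2\theta\sin\theta).
\]
For $|\theta|\le1$ we have $\cos\theta+2\theta\sin\theta\ge1+2(1-\cos\theta)$.

\smallskip\textbf{Step 4.} Conclusion.

We have $c_0\zeta b'=V'-c_0b\zeta'$. By Lemma~\ref{lem:zeta}, \eqref{eq:Ztail} and the Cauchy--Schwarz inequality,
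\[
c_0b\zeta'=c_0^{-1}(\td\omega\nabla\Phi,\nabla\cZ_\la)^2+O(t^{0+}\beta^2)\le\int\td\omega|\nabla\Phi|^2+O(t^{0+}\beta^2).
\]
Combining this with Steps 1--3 and dividing by $\zeta$ gives \eqref{eq:b}.
\end{proof}

\subsection{Energy estimates}

We remove from the energy the constant $E_W$ and the terms of order zero and one in $(U,N,\Phi)$. What remains is
\[
\cE=E[U,N,\Phi]-E_W+\int n_z|U|^2+2\Re\int N\bar U\td z .
\]
The \emph{excess energy} is
\[
\cX=\cE+\gamma'\int\omega|U|^2+f\zeta-c_0b_*b+\tfrac{c_0}2b_*^2 .
\]
We compare it with the nonnegative quantity
\[
\cP=\tfrac12\|\nabla(\Phi-b_*\cZ_\la)\|_2^2+\cQ+f\la(1-\cos\theta).
\]

\begin{lem}[Excess energy]\label{lem:X}
We have
\begin{gather}
\cX=\cP+a\mu+O(t^{0+}\beta^2),\label{eq:X1}\\
\cX'\le\frac{C\cN^2}{tL}.\label{eq:X2}
\end{gather}
\end{lem}

\begin{proof}
\textbf{Step 1.} Expansion.

By \eqref{eq:id3}, \eqref{eq:L2} and \eqref{eq:int},
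\[
\cE=\tfrac12\|\nabla\Phi\|_2^2+\cQ+a\mu-f\la\cos\theta+O(t^{0+}\beta^2).
\]
By \eqref{eq:loc}, $\int\omega|U|^2\les t^{3/2}\cN^2$. Inserting the expressions for $\zeta$ and $b$ from Lemma~\ref{lem:zeta} and completing the square gives \eqref{eq:X1}.

\smallskip\textbf{Step 2.} The derivative of $\cE$.

Let $S_1=-\Delta U+(N+n_z)U+N\td z$ and $S_2=N+|U|^2+2\Re(\bar U\td z)$. In the unknowns $(e^{i\gamma}U,N,\Phi)$, the system \eqref{eq:sys} is the Hamiltonian flow of $\cE$, forced by the errors $\Psi_j$. Thus
\begin{multline*}
\cE'=\int(\rd_tn_z)|U|^2+2\Re\int N\bar Ue^{-i\gamma}\rd_tz\\
+2(S_1,ie^{-i\gamma}\Psi_1)-(S_2,\Psi_2)-(\nabla\Phi,\nabla\Psi_3).
\end{multline*}
The first term is $O(\beta^2)$. By \eqref{eq:id1}, \eqref{eq:id2}, \eqref{eq:L2} and $\|z\|_4\les1$,
\[
\|S_1\|_{H^{-1}}+\|S_2\|_{L^2(r\ge t^{1/2})}\les\cN .
\]
Hence the last three terms are $O(t^{0+}\beta^2/t)$ by Proposition~\ref{prop:rad}. Since $f'=sf/(2t)$, \eqref{eq:int} yields
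\[
\cE'=-f'\la\cos\theta-\gamma'f\la\sin\theta+O(t^{0+}\beta^2/t).
\]

\smallskip\textbf{Step 3.} The localized mass.

By \eqref{eq:sys} and Lemma~\ref{lem:basic},
\begin{align*}
\frac d{dt}\int\omega|U|^2&=2\Im\int\omega\bar U(N\td z+\cR)+2\int(\rd_r\omega)\Im(\bar U\rd_rU)+\int(\rd_t\omega)|U|^2\\
&=f\la\sin\theta+O(L^{-1}\cN^2).
\end{align*}
Also $\gamma''\int\omega|U|^2=O(t^{-1/2}\cN^2)$. So the terms containing $\sin\theta$ cancel in $\cX'$.

\smallskip\textbf{Step 4.} Monotonicity.

Using $c_0b_*'=f$ and Lemma~\ref{lem:zeta}, and then \eqref{eq:b}, we obtain
\begin{align*}
\cX'&=f'\la(1-\cos\theta)-b_*(c_0b'-f)+O\Big(\frac{\cN^2}{tL}\Big)\\
&\le(f'\la-2fb_*)(1-\cos\theta)+\frac{C\cN^2}{tL}.
\end{align*}
Finally, $f'=(p-2)f/t$ and $\la\le2\la_*=2tb_*/p$, so $f'\la\le2fb_*$.
\end{proof}

\subsection{The unstable direction}\label{sec:fast}

It remains to handle the term $a\mu$ in \eqref{eq:X1}. We add the hypothesis
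\begin{equation}\label{eq:H2}\tag{H2}
\cX\le\beta^2 .
\end{equation}
Together with \eqref{eq:X1} and Lemma~\ref{lem:coer}, it implies
\begin{equation}\label{eq:amu}
c\cN^2+a\mu\le C\beta^2 .
\end{equation}

Let $\rho=t^{2p/3}\sim\kappa\la$ and $T=\rho^2\sim\la/\kappa$. Note that $\rho\le t$ and $T\le t^2$. We measure the amplitude of the bubble on a ball and on an annulus of radius about $\rho$. Put $\eta_0=\chi(r/\rho)$, $\eta_1=\chi(r/(2\rho))-\chi(r/\rho)$, and
\[
\varpi_j=\int W_\la^2\eta_j,\qquad A_j=\frac1{\varpi_j}\int UW_\la\eta_j .
\]
Then $\varpi_0\sim\la^2L$ and $\varpi_1\sim\la^2$. Our four variables are
\[
\sigma=-\la(\nabla\Phi,\nabla W_\la^2),\qquad \sx=\kappa\mu,\qquad \sy=\frac{|A_1|^2-1}\kappa,\qquad \sq=\frac{\Im(\bar A_0A_1)}\kappa .
\]
A dot denotes the derivative $\frac\la\kappa\frac d{dt}$, and $c_1=\|\nabla W^2\|_2^2$.

\begin{lem}[The fast system]\label{lem:fast}
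We have
\begin{gather}
\la\mu'=\sigma+O(\beta^2),\qquad \la\sigma'=-c_1a+O(\cN),\label{eq:fast1}\\
|A_0-A|+|A_1-A|+|\dot A_1|\les\kappa\cN .\label{eq:fast2}
\end{gather}
Moreover $|\sigma|+|\sq|+|\sy-a/\kappa|\les\cN$, and there is a positive function $k(t)\sim1$ such that
\begin{equation}\label{eq:fast3}
\dot\sx=\sigma+O(\beta\cN),\qquad \dot\sy=O(\cN),\qquad \dot\sq=kL^{-1}\sx+O(\cN).
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1.} The wave equation.

Clearly $|\sigma|\les\cN$. We have $\mu=\int NW_\la^2+\int W^4$, and $\int N\rd_\la W_\la^2=0$ by the choice of $\la$. Thus $\la\mu'=\sigma-\la\int\Psi_2W_\la^2$, which gives the first relation in \eqref{eq:fast1}. Next,
\[
\la\sigma'=\la^2\int\rd_t\Phi\,\Delta W_\la^2+O(|\la'|\cN).
\]
By \eqref{eq:id2} and \eqref{eq:L2}, $\rd_t\Phi=aW_\la^2-\Psi_3+O_{L^2}(\cN)$. The contribution of $\Psi_3$ is $O(\la\|\nabla\Psi_3\|_2)=O(\beta^2)$, and the second relation follows.

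\smallskip\textbf{Step 2.} The Schr\"odinger equation.

By Hardy's inequality, $\int_{r\le4\rho}|w|W_\la\les\la\rho\cN\sim\la^2\kappa\cN$. Hence $|A_j-A|\les\kappa\cN$. We now test \eqref{eq:sys} against $W_\la\eta_j$ and use \eqref{eq:id1}. Since $\cL_\la(W_\la\eta_j)$ is supported where $r\sim\rho$ and is $O(\la\rho^{-4})$ there,
\[
\int(\cL_\la w)W_\la\eta_j=O(\cN/\kappa),\qquad \int mW_\la^2\eta_j=\delta_{j0}\,\mu+O(\cN/\kappa^2).
\]
The terms $mw$, $N\td z$ and $\cR$ contribute $O(\cN^2)$, $O(\la|\fz|)$ and $O(t^{-1/2}\beta\la L^{1/2})$, respectively. Time derivatives falling on $W_\la\eta_j$ or on $\varpi_j$ contribute $O(\la L\cN)$. All of these are $O(\cN^2)$, and hence $O(\cN/\kappa)$ by \eqref{eq:rel}. Therefore
\[
i\varpi_jA_j'=\delta_{j0}\,A\mu+O(\cN/\kappa).
\]
Since $\la\sim\kappa^{-3}$, this means that
\[
\dot A_1=O(\kappa\cN),\qquad \dot A_0=-i\frac\la{\kappa\varpi_0}A\mu+O(\kappa\cN).
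\]
This proves \eqref{eq:fast2}, and the bounds on $\sq$ and $\sy-a/\kappa$ follow. It also gives \eqref{eq:fast3}, with $k=L\la\Re(\bar AA_1)/(\kappa^2\varpi_0)$. Here derivatives of $\kappa$ are harmless, because $|\dot\kappa|/\kappa\les\beta/\kappa$ and $|\sx|+|\sy|+|\sq|\les\kappa\cN$.
\end{proof}

For a small constant $\epsilon>0$, define
\[
\sh=\sx-\epsilon\sy,\qquad G=\sigma\sh+\epsilon L^{-1}\sq\sx,\qquad \cK^2=\cN^2+\sy^2+L^{-2}\sx^2 .
\]

\begin{lem}[Lyapunov function]\label{lem:G}
We can fix $\epsilon$ so that, under \eqref{eq:H1} and \eqref{eq:H2},
\begin{gather}
\dot G\ge c\cK^2-C\beta^2,\label{eq:G1}\\
\cN+|\sx|+|\sy|\les\beta+|\sh|,\qquad |\dot\sh|\les\cN,\qquad |\sh|\les L\cK,\label{eq:G2}\\
|G|\les L\cK^2,\qquad |G|\les\beta^2+\sh^2 .\label{eq:G3}
\end{gather}
\end{lem}

\begin{proof}
Lemma~\ref{lem:fast} and \eqref{eq:amu} give
\begin{align*}
(\sigma\sx)^{\textstyle\cdot}&=\sigma^2-c_1a\mu+O(\beta\cN^2+\kappa^{-1}\cN|\sx|)\ge c\cN^2-C\beta^2-C\kappa^{-2}\sx^2,\\
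(-\sigma\sy)^{\textstyle\cdot}&=c_1\sy^2+O(\cN|\sy|+\cN^2)\ge c\sy^2-C\cN^2,\\
(L^{-1}\sq\sx)^{\textstyle\cdot}&=kL^{-2}\sx^2+O(L^{-1}\cN|\sx|+\cN^2)\ge cL^{-2}\sx^2-C\cN^2 .
\end{align*}
We add the first line to $\epsilon$ times the other two. Since $\kappa^{-2}\ll L^{-2}$, this proves \eqref{eq:G1} for small $\epsilon$. Next,
\[
a\mu=(\sh+\epsilon\sy)(\sy+O(\cN))\ge\tfrac\epsilon2\sy^2-C\epsilon\cN^2-C|\sh|(|\sy|+\cN).
\]
For small $\epsilon$, this and \eqref{eq:amu} give the first bound in \eqref{eq:G2}. The other bounds follow from it, from the definitions and from Lemma~\ref{lem:fast}.
\end{proof}

\subsection{Closing the bootstrap}

The last hypothesis is
\begin{equation}\label{eq:H3}\tag{H3}
|G|\le L^2\beta^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
At time $\tau$ we have $\mu=0$, and $\sigma=0$ because $\int W^3\Lambda W=0$. By \eqref{eq:data2} and \eqref{eq:X1},
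\begin{equation}\label{eq:init}
G=0,\qquad \cX=O(\tau^{0+}\beta^2),\qquad \sh=-\epsilon(2+\kappa\xi)\xi+O(\beta)\qquad\text{at }t=\tau .
\end{equation}
Thus \eqref{eq:H1}--\eqref{eq:H3} hold strictly at $\tau$. Let $t^*(\xi)$ be the supremum of the times $t\le t_0$ such that the smooth solution exists and satisfies \eqref{eq:H1}--\eqref{eq:H3} on $[\tau,t]$. By \eqref{eq:L2}, the solution is bounded in $\cH$ on $[\tau,t^*)$. Lemma~\ref{lem:str} with \eqref{eq:split}, followed by Theorem~\ref{thm:CHN}, shows that it extends smoothly past $t^*$.

In Steps 1--3, $t\in[\tau,t^*]$, and $I$ denotes a subinterval of $[\max(\tau,t/2),t]$. On $I$ the weights $\beta,L,\kappa,T,\la$ are comparable to their values at $t$.

\smallskip\textbf{Step 1.} The remainder and the amplitude.

Integrating \eqref{eq:G1} and using \eqref{eq:H3} gives
\begin{equation}\label{eq:avg}
\int_I\cK^2\,dt'\les(|I|+L^2T)\beta^2 .
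\end{equation}
Take $I=[\max(\tau,t-T),t]$. By \eqref{eq:G2} and \eqref{eq:avg}, $\sh$ varies by $O(L\beta)$ on $I$. If $|I|=T$, then $|\sh|\les L\cK\les L^2\beta$ somewhere in $I$. Otherwise $I$ contains $\tau$, where $|\sh|\les L^{5/2}\beta$. In both cases, \eqref{eq:G2} yields
\begin{equation}\label{eq:imp1}
\cN+\kappa^{-1}|a|+\kappa|\mu|\les L^{5/2}\beta .
\end{equation}

\smallskip\textbf{Step 2.} The excess energy.

We integrate \eqref{eq:X2} from $\tau$, using \eqref{eq:avg} on dyadic intervals. With \eqref{eq:init}, we obtain
\begin{equation}\label{eq:imp2}
\cX\le CL^{-1}\beta^2 .
\end{equation}

\smallskip\textbf{Step 3.} The scale and the phase.

By \eqref{eq:fast1} and \eqref{eq:imp1}, $\la(\sigma\mu)'=\sigma^2-c_1a\mu+O(t^{0+}\beta^2)$. Together with \eqref{eq:X1} and \eqref{eq:imp2}, this gives
\[
\cP\le CL^{-1}\beta^2+c_1^{-1}\la(\sigma\mu)' .
\]
We divide by $\la$ and integrate. Since $\la|\sigma\mu|\les L^5T\beta^2$,
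\begin{equation}\label{eq:avg2}
\int_I\cP\,dt'\les(|I|+L^6T)L^{-1}\beta^2 .
\end{equation}
Lemma~\ref{lem:zeta} gives $|\zeta'-b_*|\les\cP^{1/2}+t^{0+}\beta$, and $\zeta(\tau)=\la_*(\tau)$. Summing over dyadic intervals, we find
\begin{equation}\label{eq:imp3}
|\la/\la_*-1|\les L^{-1/2}.
\end{equation}
Now take $I=[\max(\tau,t-L^6T),t]$. By \eqref{eq:fast2}, $A$ varies by $O(t^{0+})$ on $I$. If $\tau\in I$, then $\theta$ vanishes somewhere in $I$. Otherwise, \eqref{eq:avg2} and $\beta^2\theta^2\les\cP$ give a point of $I$ at which $\theta^2\les L^{-1}$. Hence
\begin{equation}\label{eq:imp4}
|\theta|\les L^{-1/2}.
\end{equation}

\smallskip\textbf{Step 4.} Choice of the initial amplitude.

For small $t_0$, the bounds \eqref{eq:imp1}, \eqref{eq:imp2}, \eqref{eq:imp3} and \eqref{eq:imp4} strictly improve \eqref{eq:H1} and \eqref{eq:H2}. Suppose, for a contradiction, that $t^*(\xi)<t_0$ for every admissible $\xi$. Then $|G|=L^2\beta^2$ at $t^*(\xi)$.

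Whenever $|G|=L^2\beta^2$, \eqref{eq:G1} and \eqref{eq:G3} give
\[
\dot G\gtrsim L\beta^2\gg(T/t)L^2\beta^2\gtrsim|(L^2\beta^2)^{\textstyle\cdot}| .
\]
So $G$ never reaches $-L^2\beta^2$, and it crosses $L^2\beta^2$ transversally, for the first time, at $t^*(\xi)$. By continuous dependence on the data, $t^*$ is a continuous function of $\xi$. The second bound in \eqref{eq:G3} shows that $\sh(t^*(\xi))\ne0$. Hence the sign of $\sh(t^*(\xi))$ does not depend on $\xi$.

Now let $\xi=\pm L^{5/2}\beta$, evaluated at $\tau$. By \eqref{eq:init}, $\mp\sh(\tau)\sim L^{5/2}\beta$. Since $|\dot\sh|\les\beta+|\sh|$, this relation persists on $[\tau,\min(t^*,\tau+cT(\tau))]$. On that interval $\dot G\gtrsim L^3\beta^2$, by \eqref{eq:G1} and \eqref{eq:G2}. In view of \eqref{eq:H3}, this forces $t^*\le\tau+cT(\tau)$. Thus $\sh(t^*)$ has opposite signs at the two endpoints, which is a contradiction.

Hence $t^*(\xi)=t_0$ for some $\xi$. For this $\xi$, the estimates \eqref{eq:L2}, \eqref{eq:imp3} and \eqref{eq:imp4} complete the proof.
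\end{proof}

\end{document}
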